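\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\SG}{\mathfrak P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Stretched exponential mixing for the weakly damped\\ stochastic KP-I equation on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Kadomtsev--Petviashvili~I (KP-I) equation on $\R^2$ with an arbitrarily small linear damping and an additive noise built from finitely many Brownian motions. Under a saturation condition that involves neither the damping nor the size of the noise, we show that the second energy space carries exactly one stationary measure, and that the laws of solutions converge to it at a stretched exponential rate. Two Brownian motions, acting in an arbitrarily narrow band of wave numbers, are enough. The equation is quasilinear and has no compact absorbing sets. The proof couples two solutions by means of a Foia\c s--Prodi-type property, which we deduce from a local smoothing estimate for their difference. The required a priori bounds are pathwise, and come from the second conservation law of KP-I and a family of spatial weights.
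\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the statistical behavior, for large times, of the damped and randomly forced KP-I equation
\begin{equation}\label{kp}
\left\{\begin{aligned}
&\p_tu+\alpha u+\p_x^3u-\p_x^{-1}\p_y^2u+u\p_xu=\sum_{j=1}^m g_j\,\p_t\beta_j,\qquad X=(x,y)\in\R^2,\\
&u(0)=u_0 .
\end{aligned}\right.
\end{equation}
The unknown $u$ is real, $\alpha$ is any positive number, and $\beta_1,\dots,\beta_m$ are independent standard Brownian motions. The profiles $g_j$ are real and band-limited: with $(\xi,\eta)$ dual to $(x,y)$,
\begin{equation}\label{band}
\widehat g_j\in C_c^\infty\big(\{(\xi,\eta):\xi\ne0\}\big).
\end{equation}
Let $\mathscr H$ be the smallest vector space that contains $g_1,\dots,g_m$ and is invariant under the maps $f\mapsto\p_x(g_jf)$. We call the profiles \emph{saturating} if $\mathscr H$ is dense in $L^2=L^2(\R^2;\R)$. This property is preserved when the profiles are multiplied by non-zero constants, and when further profiles are added. By Proposition~\ref{P:sat}, it holds for the pair
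\begin{equation}\label{pair}
g_1=\chi_1(x)\chi_2(y)\cos(kx+ly),\qquad g_2=\chi_1(x)\chi_2(y)\sin(kx+ly)
\end{equation}
whenever $kl\neq0$ and $\chi_1>0$, $\chi_2\not\equiv0$ are real functions with $\widehat\chi_1\in C_c^\infty(-|k|,|k|)$ and $\widehat\chi_2\in C_c^\infty(\R)$. For $\chi_1$ one may take the convolution of a Gaussian with the square of a real Schwartz function having a sufficiently narrow spectrum.

Let $B=\p_x^{-1}\p_y$ and $A=-\p_x^2+B^2$ be the Fourier multipliers with symbols $\eta/\xi$ and $\xi^2+\eta^2/\xi^2$. The energy space of KP-I is $\mathcal E=D(A^{1/2})\subset L^2$, with the graph norm. Our phase space is the second energy space
\[
Z=D(A),\qquad \|u\|_Z^2=\|u\|^2+\|Au\|^2+4\|u_y\|^2+\tfrac45\|u_{xx}\|^2,
\]
where $\|\cdot\|$ is the $L^2$-norm. The last two terms are dominated by $\|Au\|^2$ and are included for later convenience. We shall see in Proposition~\ref{P:path} that \eqref{kp} has a unique global solution for each $u_0\in Z$. The solutions define a Markov process in $Z$, with semigroup $\SG_tf(u_0)=\EE f(u(t))$ and dual semigroup $\SG_t^*$ on the set $\mathcal P(Z)$ of Borel probability measures. The fixed points of $\SG_t^*$, $t\ge0$, are called stationary measures.

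\begin{maintheorem}
Let $\alpha>0$, and let $g_1,\dots,g_m$ be saturating profiles satisfying \eqref{band}. Then \eqref{kp} has exactly one stationary measure $\nu\in\mathcal P(Z)$, and $\int\|u\|_Z^p\,\nu(\mathrm du)<\infty$ for all $p\ge1$. There are an absolute constant $\theta>0$ and constants $C,c>0$, depending on $\alpha$ and the profiles, such that
\begin{equation}\label{mix}
\|\SG_t^*\lambda-\nu\|_{L(\mathcal E)}^*\le C\Big(1+\int_Z\|u\|_Z\,\lambda(\mathrm du)\Big)e^{-ct^\theta}
\end{equation}
for all $\lambda\in\mathcal P(Z)$ and $t\ge0$. The distance on the left is defined in \eqref{DL}.
\end{maintheorem}

Let us comment on the statement. The hypothesis on the noise does not involve $\alpha$, so the two profiles \eqref{pair}, with any non-zero amplitudes, give mixing for every damping. The rate in \eqref{mix} is faster than any power of $t$. Uniqueness holds among all probability measures on $Z$, without moment conditions or spatial decay. On the other hand, we do not obtain $\theta=1$, and we do not treat initial data in $\mathcal E\setminus Z$. Our a priori estimates depend on the sign of the transverse dispersion and do not cover KP-II.

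For parabolic equations on bounded domains, the ergodic theory of white-forced PDEs is well developed; see the book~\cite{KS12}. Hairer and Mattingly~\cite{HM06} showed, for the Navier--Stokes system on the two-dimensional torus, that a fixed finite set of forced modes suffices for every viscosity. For weakly damped dispersive equations, Debussche and Odasso~\cite{DO05} proved polynomial mixing for the cubic Schr\"odinger (NLS) equation on an interval, and Glatt-Holtz, Martinez and Richards~\cite{GMR21} proved unique ergodicity for periodic KdV. In both papers the number of forced modes depends on the damping. Saturating white noises of finite rank have recently been treated on $\mathbb T^3$, by Liu and Lu~\cite{LL26} for the cubic wave equation, with an exponential rate, and by Liu, Lu and Shi~\cite{LLS26} for cubic NLS, with polynomial rates. For bounded noises on the circle, see~\cite{CXZ26,CXZZ26}.

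On the whole space, stationary measures for damped KdV were constructed in~\cite{EKZ18}, and uniqueness for NLS with large damping was proved in~\cite{BFZ23}. Nersesyan and Zhao~\cite{NZ24} combined Foia\c s--Prodi estimates with space-time weights to prove mixing for the Ginzburg--Landau equation on the line. Nersesyan and Pan~\cite{NP26} obtained in this way polynomial mixing for cubic NLS on the line with arbitrary damping. These two results again require a number of forced modes that depends on the parameters.

KP-I differs from the equations just listed in being quasilinear. It cannot be solved by Picard iteration in the natural Sobolev spaces~\cite{MST02a}, and its flow is not uniformly continuous on bounded subsets of $\mathcal E$~\cite{KT08}. Global well-posedness of the unforced equation is due to Molinet, Saut and Tzvetkov~\cite{MST02b}, to Kenig~\cite{Ke04} in $Z$, and to Ionescu, Kenig and Tataru~\cite{IKT08} in $\mathcal E$; see also~\cite{GM24}. We know of no earlier result on stationary measures for \eqref{kp}, even for large $\alpha$. The criteria of~\cite{LL26,LLS26} require a Lyapunov function with compact sublevel sets in the coupling topology, which is not available on the plane.

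The proof has four ingredients. The first is a pathwise dissipative estimate in $Z$, based on the conservation law used in~\cite{MST02b,Ke04}. Subtracting the noise from the solution produces terms $\p_x(g_ju)$, which do not belong to $Z$. We remove their singular part by a corrector estimated through Kato smoothing, and we restart the subtraction on time intervals whose length is the inverse of the size of the solution.

The second is a property of Foia\c s--Prodi type~\cite{FP67}: apart from finitely many directions, the difference of two nearby solutions decays in $L^2$ at a rate close to $\alpha$. It follows from a local smoothing estimate and from Ball's energy argument~\cite{Ba04}. The $x$-component of the group velocity vanishes on a curve in frequency space. Near this curve we use a quadratic functional that detects transport in $y$, and on which the quasilinear term acts only through a commutator. As in~\cite{NZ24,NP26}, spatial weights compensate for the unboundedness of the domain.

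Third, we show that the linearized equation is approximately controllable for almost every noise path. Saturation goes back to~\cite{AS05}. The use of the irregularity of the noise to separate the terms of an identity is in the spirit of~\cite{MP06,FS13,KNS20}. To check saturation for \eqref{pair}, we use an identity of Razmyslov~\cite{Ra94} for vector fields on the line.

Finally, we cancel the finitely many bad directions by shifting the noise, as in~\cite{Sh15,KNS20} for bounded noises and in~\cite{LL26,LLS26} for Gaussian ones. Our shift is selected at random among finitely many that do not depend on the path, so the Cameron--Martin formula suffices to compare the laws. A renewal argument of the type used in~\cite{DO05} and \cite[Chapter~3]{KS12} then yields the rate.

Section~\ref{S:2} contains the Foia\c s--Prodi estimate, and Section~\ref{S:3} the controllability and squeezing properties. The Main Theorem is proved in Section~\ref{S:4}. The a priori estimates, the recurrence property and the saturation of \eqref{pair} are established in the Appendix.

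\subsection*{Notation}

\emph{Function spaces.} The inner product of $L^2$ is $\la\cdot,\cdot\ra$, the $L^p$-norm is $\|\cdot\|_p$, and $\mathcal S$ is the real Schwartz class. Subscripts $x,y,t$ denote derivatives. Unless otherwise stated, $L^qL^p$ means $L^q(0,1;L^p)$. The space $H^{2,1}\supset Z$ has the norm $\|(1+\xi^2+|\eta|)\widehat f\,\|$. We put
\[
\LL=\p_xA=-\p_x^3+\p_x^{-1}\p_y^2,\qquad \sigma(\xi,\eta)=\xi^3+\eta^2/\xi .
\]
Thus $\LL$ has symbol $i\sigma$, and $e^{t\LL}$ is unitary on each $H^s$. We fix a parabolic dyadic decomposition $I=\sum_K\Delta_K$, $K=1,2,4,\dots$. The symbol of $\Delta_1$ is in $C_c^\infty$, and for $K\ge2$ the symbol of $\Delta_K$ is $\mu(\xi/K,\eta/K^2)$, with $\mu\in C_c^\infty(\R^2\setminus\{0\})$ real and even.

\smallskip\noindent
\emph{Measures and distances.} For probability measures on $\mathcal E$ we set
\begin{equation}\label{DL}
\|\lambda_1-\lambda_2\|^*_{L(\mathcal E)}=\sup\Big\{\int f\dd\lambda_1-\int f\dd\lambda_2:\ \sup|f|+\mathrm{Lip}_{\mathcal E}(f)\le1\Big\}.
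\end{equation}
Let $\Omega^\infty$ be the space of smooth paths $[0,1]\to\R^m$ vanishing at $0$, and let $\Omega$ be its completion for the norm $[\omega]=\sup_{s\ne t}|\omega(t)-\omega(s)|/|t-s|^{1/3}$. The Wiener measure $\gamma$ is a centered Gaussian measure on the separable Banach space $\Omega$. In particular, $[\omega]$ has Gaussian tails, and every ball around $0$ has positive measure.

\smallskip\noindent
\emph{Miscellaneous.} We write $\la X\ra=(1+|X|^2)^{1/2}$, and similarly $\la x\ra$. The constants $C,c>0$ may depend on $\alpha$, on the profiles, and on parameters already fixed. The exponents $p\ge1$ and $\theta>0$ are absolute. All four may change from one occurrence to the next.

\section{Foia\c s--Prodi estimate}\label{S:2}

For $\omega\in\Omega$, put $\zeta(t)=\sum_j\omega_j(t)g_j$. The pathwise form of \eqref{kp} on $[0,1]$ is the identity in $H^{-1}$
\begin{equation}\label{path}
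u(t)=u_0+\int_0^t(\LL u-\alpha u-uu_x)\dd s+\zeta(t).
\end{equation}
For $L\ge0$ we introduce the weights and seminorms
\[
\psi_L(X)=\min\{\la X\ra,L\},\qquad \mathcal N_L(u)=\|\psi_L^{1/2}u\|.
\]
The next proposition, proved in Appendix~\ref{A:wp}, contains what we need to know about individual solutions.

\begin{proposition}\label{P:path}
For all $u_0\in Z$ and $\omega\in\Omega$, equation \eqref{path} has a solution $u\in L^\infty(0,1;Z)\cap C([0,1];L^2)$, unique in this class on each interval $[0,T]$, $T\le1$. Set $S(u_0,\omega)=u(1)$.
\begin{itemize}
\item[\rm(i)] We have
\begin{gather}
\|u(t)\|\le e^{-\alpha t/2}\|u_0\|+C[\omega](1+[\omega])^2,\label{mass}\\
\sup_t\|u(t)\|_Z+\sup_KK^{1/6}\|\Delta_Ku_x\|_{L^3L^\infty}\le C(1+\|u_0\|_Z+[\omega])^p.\label{bounds}
\end{gather}
\item[\rm(ii)] If $(u_0^n,\omega^n)\to(u_0,\omega)$ in $L^2\times\Omega$ and $(u_0^n)$ is bounded in $Z$, then the corresponding solutions satisfy $u^n\to u$ in $L^\infty(L^2\cap L^\infty)$ and $u^n_x\to u_x$ in $L^1L^\infty$.
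\item[\rm(iii)] There are $\kappa\in(0,1)$, a function $\Xi(\omega)=C(1+[\omega])^p$, and a continuous function $V$ on $Z$ with $1+\|u\|_Z\le V(u)\le C(1+\|u\|_Z)^p$, such that $V_L:=V+\mathcal N_L$ satisfies
\begin{equation}\label{lyap}
V_L(S(u_0,\omega))\le\kappa V_L(u_0)+\Xi(\omega)\qquad\text{for all }L\ge0.
\end{equation}
Moreover, any solution $u'$ with the same path $\omega$ satisfies
\begin{equation}\label{lip}
\|u'(t)-u(t)\|\le\exp\Big(\sqrt{V(u_0)+\Xi(\omega)}\Big)\|u'(0)-u_0\|,\qquad 0\le t\le1.
\end{equation}
\end{itemize}
\end{proposition}

The Borel structure of $Z$ is the one inherited from $L^2$, so $S$ is measurable by (ii). Concatenating unit intervals defines the Markov process of the Introduction. Iterating \eqref{lyap} with $L=0$ and using \eqref{bounds}, we get
\begin{equation}\label{mom}
\sup_{t\ge0}\EE\|u(t)\|_Z^k\le C_k(1+\|u_0\|_Z)^{pk},\qquad k\ge1.
\end{equation}

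The difference of two solutions $u,u'$ whose paths differ by a smooth function solves
\begin{equation}\label{lin}
w_t=\LL w-\alpha w-\p_x(aw)+f
\end{equation}
with $a=(u+u')/2$. We consider this equation for any $a\in L^\infty H^{2,1}$ with $a_x\in L^1L^\infty$ and any $f\in L^\infty L^2$, and interpret it by Duhamel's formula in $H^{-1}$. For each $w(0)\in L^2$ there is a unique solution $w\in C([0,1];L^2)$, and
\begin{equation}\label{energy}
\|w(t)\|^2=e^{-2\alpha t}\|w(0)\|^2+\int_0^te^{-2\alpha(t-s)}\Big(2\la f,w\ra-\int a_xw^2\Big)\dd s .
\end{equation}
Indeed, frequency truncation and weak limits give a weakly continuous solution in $L^\infty L^2$. To see that any such solution satisfies \eqref{energy}, apply a mollifier $M_\e$ in the variable $x$, which commutes with $\LL$, and note that $\p_x[M_\e,a]w\to0$ in $L^1L^2$ by Friedrichs' lemma. Uniqueness and strong continuity follow.

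We first show that the high frequencies of $w$ spend little time in bounded regions.

\begin{lemma}\label{L:smooth}
Let $w$ solve \eqref{lin}, with $\|a\|_{L^\infty H^{2,1}}+\|w\|_{L^\infty L^2}+\|f\|_{L^\infty L^2}\le M$. Then
\[
\int_0^1\int_{|X|\le R}|\Delta_Kw|^2\dd X\dd t\le C_{M,R}K^{-1/2}\qquad\text{for all }R>0,\ K\ge2.
\]
\end{lemma}

\begin{proof}
Write $\mu=\mu_1+\mu_2$, with real even $\mu_i\in C_c^\infty$, $\operatorname{supp}\mu_1\subset\{|\eta|<\xi^2\}$ and $\operatorname{supp}\mu_2\subset\{\eta\ne0\}$. Accordingly, $\Delta_K=Q_1+Q_2$.

\emph{Step 1: transport in $x$.} On the support of the symbol of $Q_1$ we have $\sigma_\xi=3\xi^2-\eta^2/\xi^2\ge cK^2$. Also $\|Q_1(f-\alpha w-\p_x(aw))\|\le CK$, since $H^{2,1}\subset L^\infty$. Duhamel's formula and the Kato estimate \eqref{kato} show that
\[
\sup_x\int_I\int_\R|Q_1w|^2\dd y\dd t\le CK^{-2}
\]
on each interval $I$ of length $1/K$. Summing over $K$ intervals and integrating over $|x|\le R$, we get the bound $C_{M,R}K^{-1}$ for $Q_1w$.

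\emph{Step 2: a functional for transport in $y$.} Let $\varphi(y)=\arctan y$ and $W=\p_y^{-1}Q_2w$. Define
\[
\mathcal M(w)=\int\varphi\, W_xW_y=\la Tw,w\ra,\qquad T=\frac1{2K}(Q_3^*\varphi Q_2+Q_2^*\varphi Q_3),\qquad Q_3=K\p_x\p_y^{-1}Q_2 .
\]
The operator $T$ is self-adjoint, commutes with $\p_x$, and has norm $O(K^{-1})$. It contains a factor $\p_x$, so $T\LL$ is bounded. The computations below are therefore justified by removing the frequencies $|\xi|<\e$ from $w$ and letting $\e\to0$.

Along the free flow $w_t=\LL w$ we have $W_{xt}=W_{yy}-W_{xxxx}$. Integration by parts gives
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\mathcal M&=\int(2\varphi W_y+\varphi'W)(W_{yy}-W_{xxxx})\\
&=-2\int\varphi'W_y^2+\frac12\int\varphi'''W^2-\int\p_y(\varphi W_{xx}^2).
\end{align*}
The last integral is zero, $W_y=Q_2w$, and $\|W\|\le CK^{-2}\|w\|$. Hence, along \eqref{lin},
\begin{equation}\label{dM}
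\frac{\mathrm d}{\mathrm dt}\mathcal M=-2\int\varphi'|Q_2w|^2-2\la Tw,\p_x(aw)\ra+O(K^{-1}).
\end{equation}

\emph{Step 3: the quasilinear term.} Since $\p_xT$ is skew-adjoint,
\[
-2\la Tw,\p_x(aw)\ra=2\la a\p_xTw,w\ra=\la[a,\p_xT]w,w\ra .
\]
The operator $\p_xT$ is a sum of two products $Q\varphi Q'$, where $Q$ and $Q'$ are convolutions with kernels of the form $K^3h(Kx,K^2y)$, with $h\in\mathcal S$ independent of $K$. The H\"older estimate \eqref{holder} and Young's inequality give $\|[a,Q]\|+\|[a,Q']\|\le CK^{-1/2}$. As $a$ commutes with $\varphi$, the middle term in \eqref{dM} is $O(K^{-1/2})$. It remains to integrate \eqref{dM} in time, using $\mathcal M=O(K^{-1})$ and $\varphi'\ge(1+R^2)^{-1}$ for $|X|\le R$.
\end{proof}

\begin{proposition}\label{P:FP}
Let $u^n$ and $\tilde u^n$ be two sequences of solutions whose data and paths converge to $(u_0,\omega)$ as in Proposition~\ref{P:path}{\rm(ii)}. Let $w_n$ solve \eqref{lin} with coefficient $a_n=(u^n+\tilde u^n)/2$ and force $f_n$. Assume that $w_n(0)\rightharpoonup w_0$ weakly in $L^2$ and $f_n\to f$ in $L^\infty L^2$. Then
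\begin{equation}\label{FP}
\|w_n(1)\|^2-e^{-2\alpha}\|w_n(0)\|^2\longrightarrow\|w(1)\|^2-e^{-2\alpha}\|w_0\|^2,
\end{equation}
where $w$ solves \eqref{lin} with coefficient $u$, force $f$, and $w(0)=w_0$.
\end{proposition}

\begin{proof}
By \eqref{bounds} and \eqref{energy}, the sequence $w_n$ is bounded in $L^\infty L^2$. The functions $e^{-t\LL}w_n$ are then uniformly Lipschitz with values in $H^{-1}$, so each subsequence has a further subsequence converging weakly in $L^2$ at every time. Since $a_n\to u$ uniformly, the limit solves the equation for $w$. Thus $w_n(t)\rightharpoonup w(t)$ for all $t$. For fixed $K$, it follows that $\Delta_Kw_n\to\Delta_Kw$ pointwise and boundedly. Together with Lemma~\ref{L:smooth}, this gives
\begin{equation}\label{loc}
w_n\to w\quad\text{in }L^2([0,1]\times\{|X|\le R\})\text{ for every }R.
\end{equation}

Now $\p_xa_n\to u_x$ in $L^1L^\infty$. Moreover, $\|\mathbf 1_{|X|>R}u_x\|_{L^1L^\infty}\to0$ as $R\to\infty$, because the series $\sum_K\Delta_Ku_x$ converges in $L^1L^\infty$ and each $\Delta_Ku_x(t)$ vanishes at infinity. These facts and \eqref{loc} allow us to pass to the limit in the time integral in \eqref{energy}, which proves \eqref{FP}.
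\end{proof}

Given $(u_0,\omega)$, let $J$ be the operator $w(0)\mapsto w(1)$ defined by \eqref{lin} with $a=u$ and $f=0$. Let $\mathsf P_N$ be the orthogonal projection onto the first $N$ vectors of an orthonormal basis $(e_i)$ of $L^2$.

\begin{corollary}\label{C:FP}
For all $u_0\in Z$ and $\omega\in\Omega$, we have $\limsup_{N\to\infty}\|J(I-\mathsf P_N)\|\le e^{-\alpha}$.
\end{corollary}

\begin{proof}
Any sequence of unit vectors $w_N\in\ker\mathsf P_N$ tends weakly to zero. By \eqref{FP} with $u^n=\tilde u^n=u$ and $f_n=0$, we get $\|Jw_N\|\to e^{-\alpha}$.
\end{proof}

\section{Squeezing estimate for the controlled equation}\label{S:3}

Let $\Omega_*$ be the Borel set of paths $\omega\in\Omega$ such that, for every rational $s\in[0,1)$, the sequence $\sqrt n\,(\omega(s+1/n)-\omega(s))$ is dense in $\R^m$. By Fatou's lemma and Blumenthal's zero-one law, this sequence visits any given ball infinitely often with probability one. Hence $\gamma(\Omega_*)=1$.

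For $h\in\Omega^\infty$, let $\mathcal Ah=w(1)$, where $w$ solves \eqref{lin} with $a=u$, $w(0)=0$ and $f=\sum_j\dot h_jg_j$.

\begin{proposition}\label{P:dense}
If the profiles are saturating, then $\mathcal A(\Omega^\infty)$ is dense in $L^2$ for all $u_0\in Z$ and $\omega\in\Omega_*$.
\end{proposition}

\begin{proof}
In this proof, constants may depend on all the functions involved.

\emph{Step 1: duality.} Let $\rho_1$ be orthogonal to the range of $\mathcal A$. Let $\rho\in C([0,1];L^2)$ solve $\rho_t=\LL\rho+\alpha\rho-u\rho_x$ with $\rho(1)=\rho_1$. This equation is treated in the same way as \eqref{lin}, and the same mollification gives $\frac{\mathrm d}{\mathrm dt}\la\rho,w\ra=\la\rho,f\ra$ for all solutions of \eqref{lin} with $a=u$. Therefore $\la\rho(t),g_j\ra=0$ for all $t$ and $j$. It also follows that
\begin{equation}\label{test}
\frac{\mathrm d}{\mathrm dt}\la\rho,G\ra=\la\rho,\,G_t-\LL G+\alpha G+\p_x(uG)\ra
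\end{equation}
whenever $G$, $G_t$, $\LL G$ and $\p_x(uG)$ belong to $L^\infty L^2$. In particular, $\la\rho,f\ra$ is Lipschitz in time for $f\in\p_x\mathcal S$. Note that $g_j\in\p_x\mathcal S$ by \eqref{band}.

It suffices to prove the following claim: if $f\in\p_x\mathcal S$ and $\la\rho,f\ra\equiv0$, then the Lipschitz functions $b_j=\la\rho,\p_x(g_jf)\ra$ vanish identically. Indeed, $\rho_1$ is then orthogonal to $\mathscr H$. Write $u=U+\zeta$. For such $f$, formula \eqref{test} gives
\begin{equation}\label{ident}
\sum_jb_j(t)\omega_j(t)=\la\rho(t),\LL f\ra-\la\rho(t),\p_x(fU(t))\ra .
\end{equation}
This holds for all $t$, as both sides are continuous. We show next that the two terms on the right are H\"older continuous with exponent $1/2$.

\emph{Step 2: the first term.} The function $\LL f$ belongs to $\mathcal S$. For $0<\delta\le1$, let $G$ be its part with frequencies $|\xi|>\delta$. Then $\|\LL f-G\|\le C\delta^{1/2}$, $\|\LL G\|\le C\delta^{-1/2}$, and $\|\p_x(uG)\|\le C$. By \eqref{test}, the increment of $\la\rho,\LL f\ra$ between $s$ and $t$ is at most $C(\delta^{1/2}+\delta^{-1/2}|t-s|)$. Take $\delta=|t-s|$.

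\emph{Step 3: the second term.} For $N\ge1$, let $U_N=\mathbf 1_{[0,N^2]}(A)U$ and $G=\p_x(fU_N)$. Since $U$ is bounded in $Z$ and $-\p_x^2\le A$,
\[
\|\p_x(fU)-G\|\le CN^{-1},\qquad \|\p_x^3U_N\|+\|\LL U_N\|\le CN.
\]
We have $\p_tU_N=\LL U_N+R_N$, where $R_N$ is the corresponding truncation of $\LL\zeta-\alpha u-uu_x$. Both $R_N$ and $\p_xR_N$ are bounded in $L^2$, because $H^{2,1}$ is an algebra. Furthermore,
\[
G_t-\LL G=f_x\LL U_N-[\p_x\LL,f]U_N+\p_x(fR_N).
\]
As $\p_x\LL=-\p_x^4+\p_y^2$, the commutator involves only $\p_x^iU_N$ with $i\le3$ and $\p_yU_N$. Thus $\|G_t-\LL G\|\le CN$. By \eqref{sob}, we also have $\|\p_x(uG)\|\le\|u_x\|_4\|G\|_4+\|u\|_\infty\|G_x\|\le C$. The increment of $\la\rho,\p_x(fU)\ra$ is therefore at most $C(N^{-1}+N|t-s|)$. Take $N=|t-s|^{-1/2}$.

\emph{Step 4: conclusion.} By \eqref{ident}, Steps 2 and 3, and the Lipschitz continuity of $b=(b_1,\dots,b_m)$,
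\[
|b(s)\cdot(\omega(t)-\omega(s))|\le C|t-s|^{1/2}.
\]
Since $\omega\in\Omega_*$, this forces $b(s)=0$ for rational $s<1$, and hence for all $s$.
\end{proof}

\begin{proposition}\label{P:squeeze}
Let the profiles be saturating, and let $u_0\in Z$, $\omega\in\Omega_*$ and $R>0$. There are $\delta>0$ and a bounded linear map $\Gamma$ from $L^2$ to a finite-dimensional subspace of $\Omega^\infty$ such that
\begin{equation}\label{squeeze}
\|S(v',\omega'+\Gamma(v'-v))-S(v,\omega')\|\le e^{-\alpha/2}\|v'-v\|
\end{equation}
whenever $\|v\|_Z,\|v'\|_Z\le R$ and $\|v-u_0\|,\ \|v'-u_0\|,\ [\omega'-\omega]<\delta$.
\end{proposition}

\begin{proof}
Put $q=e^{-3\alpha/4}$. By Corollary~\ref{C:FP}, $\|J(I-\mathsf P_N)\|<q$ for some $N$. By Proposition~\ref{P:dense}, there are $h^1,\dots,h^N\in\Omega^\infty$ for which the norms $\|Je_i+\mathcal Ah^i\|$ are as small as we wish. Setting $\Gamma w=\sum_{i\le N}\la w,e_i\ra h^i$, we can thus arrange that $\|J+\mathcal A\Gamma\|\le q$.

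Suppose that \eqref{squeeze} fails for $\delta=1/n$ at some $(v_n,v_n',\omega_n')$, for every $n$. Then $v_n\ne v'_n$. Let $w_n$ be the difference of the two corresponding solutions, divided by $\|v'_n-v_n\|$. Along a subsequence, $w_n(0)\rightharpoonup w_0$ with $\|w_0\|\le1$. The function $w_n$ solves \eqref{lin} with force $\sum_jg_j\p_t(\Gamma w_n(0))_j$, and these forces converge in $L^\infty L^2$ because $\Gamma$ has finite rank. Proposition~\ref{P:FP} yields
\[
\lim_n\|w_n(1)\|^2=e^{-2\alpha}(1-\|w_0\|^2)+\|(J+\mathcal A\Gamma)w_0\|^2\le q^2 .
\]
This contradicts $\|w_n(1)\|>e^{-\alpha/2}$.
\end{proof}

\section{Proof of the Main Theorem}\label{S:4}

From now on, $u_n$ denotes the value of a solution at the integer time $n$, and $\omega^n\in\Omega$ the increment of its noise on $[n,n+1]$.

\subsection{Construction of the coupling process}\label{S:41}

Set
\begin{equation}\label{const}
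M=\int\Xi\dd\gamma,\qquad R_0=\frac{4M}{1-\kappa},\qquad C_1=\frac{6M}{1-\kappa}.
\end{equation}
Choose $\e\in(0,1/2)$ and $R$ such that
\begin{equation}\label{eps}
\tfrac32\alpha\e+\tfrac12(C_1+3)\sqrt\e\le\tfrac14\alpha,\qquad R=C_1/\e .
\end{equation}
Fix a compact set $\mathcal K\subset\Omega_*$ with $\gamma(\mathcal K)\ge1-\e$. The set
\[
\mathcal C=\{u\in Z:\|u\|_Z\le R,\ \|\la X\ra^{1/2}u\|\le R\}
\]
is compact in $L^2$ by Rellich's theorem. Apply Proposition~\ref{P:squeeze} at each point of $\mathcal C\times\mathcal K$. We obtain finitely many points $(\bar u^i,\bar\omega^i)$, $i\ge1$, with radii $\delta_i$ and maps $\Gamma_i$, such that the sets
\[
\{\|u-\bar u^i\|<\delta_i/3\}\times\{[\omega-\bar\omega^i]<\delta_i/2\}
\]
cover $\mathcal C\times\mathcal K$. Let $d_0=\min_i\delta_i/6$, and fix $L$ so large that
\begin{equation}\label{near}
V_L(u)\le R\quad\Longrightarrow\quad\operatorname{dist}_{L^2}(u,\mathcal C)<d_0 .
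\end{equation}
This is possible: a sequence $v_n$ with $V_{L_n}(v_n)\le R$ and $L_n\to\infty$ is precompact in $L^2$, and its limit points lie in $\mathcal C$ by lower semicontinuity.

Let $\phi_i:\Omega\to[0,1]$ be Lipschitz, equal to $1$ for $[\omega-\bar\omega^i]\le\delta_i/2$ and to $0$ for $[\omega-\bar\omega^i]\ge\delta_i$. Put $I(u)=\{i:\|u-\bar u^i\|<\delta_i/2\}$ and
\[
\pi_i(u,\omega)=\frac{\mathbf 1_{i\in I(u)}\,\phi_i(\omega)}{\max\{1,\sum_{k\in I(u)}\phi_k(\omega)\}},\qquad \pi_0=1-\sum_{i\ge1}\pi_i,\qquad\Gamma_0=0.
\]
The functions $\pi_i$ take values in $[0,1]$ and are Lipschitz in $\omega$, uniformly in $u$. By \eqref{near} and the choice of the cover, $\pi_0(u,\omega)=0$ when $V_L(u)\le R$ and $\omega\in\mathcal K$.

We now describe a \emph{controlled step} from a pair $(u,u')$. Draw $\omega$ with law $\gamma$. If
\begin{equation}\label{adm}
\|u\|_Z\le R,\qquad\|u'\|_Z\le R,\qquad\|u-u'\|\le d_0,
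\end{equation}
draw an index $i\ge0$ with probabilities $\pi_i(u,\omega)$; otherwise take $i=0$. Set $\hat\omega=\omega+h^i$, where $h^i=\Gamma_i(u'-u)$.

Let $D$ be the density of the law of $\hat\omega$ with respect to $\gamma$. It equals $1$ if \eqref{adm} fails. Otherwise the Cameron--Martin formula gives
\[
D(\omega)=\sum_{i\ge0}\pi_i(u,\omega-h^i)D_i(\omega),\qquad D_i(\omega)=\exp\Big(\int_0^1\dot h^i\cdot\mathrm d\omega-\frac12\int_0^1|\dot h^i|^2\dd t\Big).
\]
Since $\int D_i\dd\gamma=1$ and $\int(D_i-1)^2\dd\gamma=\exp(\int_0^1|\dot h^i|^2\dd t)-1$, we have
\[
\int|D-1|\dd\gamma\le\sum_{i\ge0}\int\big(|\pi_i(u,\omega-h^i)-\pi_i(u,\omega)|+|D_i-1|\big)\dd\gamma\le C\|u-u'\|.
\]
Take $\omega'=\hat\omega$ with probability $\min\{1,1/D(\hat\omega)\}$. In the remaining case, draw $\omega'$ from the normalized measure $(1-D)_+\gamma$. Then $\omega'$ has law $\gamma$, and
\begin{equation}\label{fail}
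\PP(\omega'\ne\hat\omega)\le C\|u-u'\|.
\end{equation}
The new pair is $(u_1,u_1')=(S(u,\omega),S(u',\omega'))$. The whole construction is measurable in $(u,u')$.

On the event $\{\omega'=\hat\omega\}$, we can apply \eqref{squeeze} if $i\ne0$ and \eqref{lip} if $i=0$. Therefore, on this event,
\begin{equation}\label{step}
\|u_1-u_1'\|\le\|u-u'\|\cdot
\begin{cases}
e^{-\alpha/2}&\text{if \eqref{adm} holds, }V_L(u)\le R,\text{ and }\omega\in\mathcal K,\\
\exp\sqrt{V(u)+\Xi(\omega)}&\text{in all cases.}
\end{cases}
\end{equation}

\subsection{Decoupling estimates}

For $d>0$, let
\begin{equation}\label{Dd}
\mathcal D_d=\{(u,u')\in Z^2:V(u)+V(u')\le R_0,\ \|u-u'\|\le d\}.
\end{equation}
Consider the Markov chain $(u_n,u_n')$ obtained by repeating the controlled step. Let $\omega^n,\hat\omega^n,\omega'^n$ be the paths used to pass from time $n$ to time $n+1$, and let $\mathcal F_n$ be generated by the first $n$ steps. Each of the two sequences $(\omega^n)$ and $(\omega'^n)$ is i.i.d.\ with law $\gamma$.

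\begin{lemma}\label{L:attempt}
There are $d>0$ and a stopping time $\tau\ge1$ such that, uniformly in $(u_0,u_0')\in\mathcal D_d$,
\[
\|u_n-u_n'\|\le d_0e^{-\alpha n/4}\ \text{ for }n<\tau,\qquad\PP(\tau<\infty)\le\tfrac12,\qquad\PP(n\le\tau<\infty)\le Ce^{-cn^\theta}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the stopping time.} For a parameter $r\ge1$, let $B_n$ be the event that at least one of the inequalities
\begin{equation}\label{sums}
\sum_{j<n}\Xi(\omega^j)\le\tfrac32Mn+r,\qquad\sum_{j<n}\Xi(\omega'^j)\le\tfrac32Mn+r,\qquad\#\{j<n:\omega^j\notin\mathcal K\}\le2\e n+r
\end{equation}
is violated. We have $\gamma(\Xi>s)\le C\exp(-cs^{2/p})$. Truncating $\Xi$ at the level $(n+r)^{1/4}$ and applying Hoeffding's inequality, we find
\begin{equation}\label{LD}
\PP(B_n)\le C\exp(-c(n+r)^\theta),
\end{equation}
with constants independent of $r$. Let $\tau$ be the first $n\ge1$ such that $B_n$ occurs or $\omega'^{n-1}\ne\hat\omega^{n-1}$.

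\emph{Step 2: contraction before $\tau$.} Put $Y_j=V_L(u_j)+V(u_j')+\Xi(\omega^j)$. Call $j$ \emph{bad} if $Y_j>R$ or $\omega^j\notin\mathcal K$, and let $b_n$ be the number of bad $j<n$. Below, $C_2,C_3,C_4\ge0$ depend on $L$ and $r$, but not on $d$ or on the initial pair. Since $V_L(u_0)\le(1+\sqrt L)R_0$, summing \eqref{lyap} gives, for $n<\tau$,
\[
\sum_{j<n}Y_j\le C_1n+C_2,\qquad b_n\le\frac{C_1n+C_2}R+2\e n+r\le3\e n+C_3 .
\]
It is essential here that $C_1$ does not depend on $L$. Using $2\sqrt Y\le\sqrt\e\,Y+1/\sqrt\e$ and \eqref{eps}, we obtain
\begin{equation}\label{logs}
-\frac\alpha2(n-b_n)+\sum_{j<n,\ j\text{ bad}}\sqrt{Y_j}\le-\frac{\alpha n}4+C_4,\qquad n<\tau.
\end{equation}
Let $d\le d_0e^{-C_4}$. We claim that $\|u_n-u'_n\|\le de^{C_4-\alpha n/4}$ for $n<\tau$. If this is known at all times $j<n$, then the distance at these times is at most $d_0$. So the first line of \eqref{step} applies at each $j<n$ that is not bad, the second line applies at the others, and \eqref{logs} gives the claim at time $n$.

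\emph{Step 3: choice of the parameters.} By \eqref{fail}, \eqref{LD} and Step 2,
\[
\PP(\tau=n)\le C\exp(-c(n+r)^\theta)+Cde^{C_4-\alpha(n-1)/4}.
\]
The sum over $n\ge1$ is at most $1/2$ if we take first $r$ large and then $d$ small. The tail estimate follows as well.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of the Main Theorem]
\emph{Step 1: successive attempts.} Fix $d$ as in Lemma~\ref{L:attempt}. Let $u_0,u_0'\in Z$, and write $\mathbf V_n=V(u_n)+V(u'_n)$. We drive both solutions by the same noise until the first integer time $\vartheta$ at which the pair belongs to $\mathcal D_d$. We then make an \emph{attempt}, that is, we use controlled steps until the time $\tau$ of Lemma~\ref{L:attempt}, counted from the start of the attempt. If $\tau$ is finite, we go back to a common noise until the next visit to $\mathcal D_d$, and so on. At each step, each of the two noises has conditional law $\gamma$ given the past. Hence both components are solutions of \eqref{kp}.

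By Lemma~\ref{L:rec}, $\PP(\vartheta>n)\le C\mathbf V_0e^{-cn}$. Let $\Theta$ be the time from the start of an attempt to the start of the next one, with $\Theta=\infty$ if $\tau=\infty$. For a pair starting in $\mathcal D_d$, inequality \eqref{lyap} gives $\EE\mathbf V_k\le2R_0$. By the Markov property and Lemmas~\ref{L:attempt} and~\ref{L:rec},
\[
\PP(\Theta>n,\ \tau<\infty)\le\PP(n/2\le\tau<\infty)+\sum_{k<n/2}Ce^{-cn/2}\,\EE\mathbf V_k\le Ce^{-cn^\theta}.
\]
The probability that the first $k$ attempts all fail is at most $2^{-k}$. Let $\ell$ be the starting time of the attempt that never fails. If $\ell>n$, then either $\vartheta>n/2$, or more than $\sqrt n$ attempts fail, or one of the first $\sqrt n$ attempts fails with $\Theta>\sqrt n/2$. After halving $\theta$, we get
\begin{equation}\label{ell}
\PP(\ell>n)\le C\mathbf V_0e^{-cn^\theta}.
\end{equation}

\emph{Step 2: convergence of the laws.} Let $t\in[n,n+1]$. Use the coupling above up to time $n$, and a common noise $\omega^n$ on $[n,n+1]$. On $\{\ell\le n/2\}$ we have $\|u_n-u_n'\|\le d_0e^{-\alpha n/8}$. Next, $V(u_n)+\Xi(\omega^n)\le\kappa^nV(u_0)+\sum_{j\le n}\Xi(\omega^j)$, so \eqref{LD} implies
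\[
\PP\Big(\sqrt{V(u_n)+\Xi(\omega^n)}>\alpha n/16\Big)\le C\mathbf V_0e^{-cn^\theta}.
\]
In view of \eqref{lip} and \eqref{ell}, the difference $w=u(t)-u'(t)$ satisfies $\EE\min\{1,\|w\|\}\le C\mathbf V_0e^{-ct^\theta}$. The inequality $\|w\|_{\mathcal E}^2\le C\|w\|\|w\|_Z$, the Cauchy--Schwarz inequality and \eqref{mom} then give
\[
\|\SG^*_t\delta_{u_0}-\SG_t^*\delta_{u_0'}\|^*_{L(\mathcal E)}\le2\,\EE\min\{1,\|w\|_{\mathcal E}\}\le C(1+\|u_0\|_Z+\|u_0'\|_Z)^pe^{-ct^\theta}.
\]
The left-hand side is at most $2$. Taking $p$-th roots and changing $C,c$, we obtain
\begin{equation}\label{two}
\|\SG^*_t\delta_{u_0}-\SG_t^*\delta_{u_0'}\|^*_{L(\mathcal E)}\le C(1+\|u_0\|_Z+\|u_0'\|_Z)e^{-ct^\theta}.
\end{equation}

\emph{Step 3: the stationary measure.} Take $u_0=0$ in \eqref{two}, and integrate in $u_0'$ against $\SG_s^*\delta_0$. By \eqref{mom}, the family $\SG_t^*\delta_0$ is Cauchy as $t\to\infty$ for the complete metric \eqref{DL}. Let $\nu$ be its limit. By \eqref{mom} and lower semicontinuity, $\nu(Z)=1$ and $\|u\|_Z$ has finite moments of all orders under $\nu$.

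All these measures are carried by $Z$, so they converge weakly on $Z$ endowed with the topology of $L^2$. If $f$ is bounded and continuous for this topology, then so is $\SG_sf$, by \eqref{lip} and dominated convergence. Hence $\nu$ is stationary. Integrating \eqref{two} against $\lambda\otimes\nu$ proves \eqref{mix}. Finally, $\SG_tf(u_0)\to\int f\dd\nu$ for every $u_0\in Z$ and every bounded Lipschitz function $f$ on $\mathcal E$. By dominated convergence, each stationary measure in $\mathcal P(Z)$ equals $\nu$.
\end{proof}

\appendix
\setcounter{section}{0}
\refstepcounter{section}
\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

\subsection{Sobolev and dispersive inequalities}

Bernstein's inequality takes the form $\|\Delta_Kf\|_\infty\le CK^{3/r}\|\Delta_Kf\|_r$, and $\|\Delta_Kf\|\le CK^{-2}\|f\|_{H^{2,1}}$. Summation over $K$ gives
\begin{equation}\label{holder}
|f(X)-f(X')|\le C\|f\|_{H^{2,1}}\big(|x-x'|+|y-y'|^{1/2}\big)^{1/2},
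\end{equation}
as well as the first of the inequalities
\begin{equation}\label{sob}
\|f\|_\infty\le C\|f\|^{1/4}\|f\|_{H^{2,1}}^{3/4},\qquad\|f_x\|_4^2\le3\|f\|_\infty\|f_{xx}\|,\qquad\|f_x\|^2+\|Bf\|^2\le\|f\|\|Af\|.
\end{equation}
The other two follow by integration by parts. In particular, $H^{2,1}$ is an algebra. Since $\p_y\int f_x^2\dd x=-2\int f_{xx}f_y\dd x$, we also have
\begin{equation}\label{trace}
\|f_x\|_{L^\infty_yL^2_x}^2\le2\|f_{xx}\|\|f_y\|.
\end{equation}

We use two estimates for the free group:
\begin{gather}
\|e^{t\LL}f\|_{L^3(\R;L^6)}\le C\|f\|,\label{stri}\\
\big\||\sigma_\xi|^{1/2}(D)e^{t\LL}f\big\|_{L^\infty_xL^2_{t,y}}\le C\|f\|.\label{kato}
\end{gather}
The first is the case $(q,r)=(3,6)$ of the Strichartz estimates for KP, which hold in $L^q(\R;L^r)$ for $1/q+1/r=1/2$, $q>2$; see~\cite{Sa93}. The second is Kato smoothing, and is proved as in~\cite{KPV91}. For each $\eta\ne0$ the $\xi$-axis splits into four intervals on which $\sigma$ is monotone. On each of them one takes $\sigma$ as the variable of integration and applies Plancherel's theorem in $(t,y)$.

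Let $P_0$ be the projection onto the frequencies $|\xi|\le1$. For $0\le t-s\le1$, we have
\begin{equation}\label{dual}
\Big\|\int_s^te^{(t-r)\LL}P_0BF(r)\dd r\Big\|\le C\|\la x\ra F\|_{L^2((s,t)\times\R^2)}.
\end{equation}
This is immediate for the frequencies with $|\eta/\xi|\le2$. Where $|\xi|\le1$ and $|\eta/\xi|>2$, we have $|\eta/\xi|\le2|\sigma_\xi|^{1/2}$. The dual of \eqref{kato} bounds that part by $C\|F\|_{L^1_xL^2_{t,y}}$, and we conclude by the Cauchy--Schwarz inequality in $x$.

\subsection{The second conservation law}

Let $\Pi=\Pi_N$ be the projection onto the frequencies $\{N^{-1}\le|\xi|\le N,\ |\eta|\le N\}$. For $U\in\Pi L^2$, set
\begin{equation}\label{G}
v=BU,\qquad z=AU-\tfrac12\Pi(U^2),\qquad\GG(U)=\int\Big(z^2+4U_y^2+\tfrac45U_{xx}^2-Uv^2-UU_x^2\Big).
\end{equation}
The truncated KP-I equation, without damping or noise, is $U_t=z_x$. Up to normalization and the presence of $\Pi$, the functional $\GG$ is the conserved quantity used in~\cite{MST02b,Ke04}. We need to estimate the error caused by the truncation.

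\begin{lemma}\label{L:cons}
There are numbers $\e_N\to0$ such that $|D\GG(U)[z_x]|\le\e_N(1+\|U\|_Z)^5$ for all $U\in\Pi L^2$.
\end{lemma}

\begin{proof}
A dot denotes differentiation along $U_t=z_x$. Put
\[
Q=U_{xxx}+UU_x,\qquad H=U_x^2-\tfrac13U^3,\qquad r=(I-\Pi)(UU_x).
\]
Then $z_x=v_y-Q+r$, $v_x=U_y$, $\dot v=z_y$, and $\dot z=\LL z-\Pi(Uz_x)$. All these functions belong to every $H^s$, so we may integrate by parts freely. First,
\[
\Big(\int z^2\Big)^{\textstyle\cdot}=-2\int zUz_x,\qquad\Big(\int Uv^2\Big)^{\textstyle\cdot}=2\int z_xv^2-2\int zUv_y .
\]
Since $\int v_yv^2=0$, it follows that
\begin{equation}\label{c1}
\Big(\int(z^2-Uv^2)\Big)^{\textstyle\cdot}=2\int(Q-r)(v^2+zU).
\end{equation}
Next, $\int QH=-2\int U_xU_{xx}^2$. Therefore
\begin{align*}
\int Qv^2&=-2\int(U_{xx}+\tfrac12U^2)vU_y=2\int U_xU_y^2-\int v_yH\\
&=2\int U_x(U_y^2+U_{xx}^2)-\int(z_x-r)H,\\
\int QzU&=-\int z_x\big(UU_{xx}-\tfrac12U_x^2+\tfrac13U^3\big).
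\end{align*}
Thus the right-hand side of \eqref{c1} equals
\[
4\int U_x(U_y^2+U_{xx}^2)-\int z_x(U_x^2+2UU_{xx})+2\int r(H-v^2-zU).
\]
The derivatives of $\int U_y^2$, $\int U_{xx}^2$ and $\int UU_x^2$ are, respectively,
\[
-\int U_xU_y^2,\qquad-5\int U_xU_{xx}^2,\qquad-\int z_x(U_x^2+2UU_{xx}).
\]
Adding up, we find
\begin{equation}\label{c2}
\dot\GG=2\int r(H-v^2-zU).
\end{equation}
Write $r=\tilde r_x$, with $\tilde r=(I-\Pi)U^2/2$. The function $(1+\xi^2+|\eta|)^{-1}$ is square integrable, and the supremum of $|\xi|(1+\xi^2+|\eta|)^{-1}$ over the frequencies removed by $\Pi$ tends to zero. Hence $\|r\|+\|\tilde r\|_\infty\le o(1)\|U^2\|_{H^{2,1}}\le o(1)\|U\|_Z^2$ as $N\to\infty$. The lemma follows from \eqref{c2}, the bound $\|H\|+\|zU\|\le C(1+\|U\|_Z)^3$, and the identity $\int rv^2=-2\int\tilde rvU_y$.
\end{proof}

\subsection{A priori estimates}

Let $N$ be so large that $\Pi g_j=g_j$ for all $j$. In this subsection, $u$ solves the truncated equation
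\begin{equation}\label{gal}
u(t)=\Pi u_0+\int_0^t\big(\LL u-\alpha u-\Pi(uu_x)\big)\dd s+\sum_j\omega_j(t)g_j,
\end{equation}
which is an ordinary differential equation in $\Pi L^2$. The letter $P$ stands for quantities of the form $C(1+\|u_0\|+[\omega])^p$, independent of $N$. They involve only the $L^2$-norm of $u_0$.

\begin{lemma}\label{L:apriori}
The solution of \eqref{gal} exists on $[0,1]$ and satisfies \eqref{mass}. If $N$ is sufficiently large, depending on $u_0$ and $\omega$, then
\begin{equation}\label{Zest}
\sup_{t\le1}\|u(t)\|_Z\le2\|u_0\|_Z+P,\qquad\|u(1)\|_Z\le e^{-\alpha/2}\|u_0\|_Z+P.
\end{equation}
\end{lemma}

\begin{proof}
On an interval $[s,s+h]$, we subtract only the noise accumulated since time $s$. Thus, in this proof, $\zeta(t)=\sum_j(\omega_j(t)-\omega_j(s))g_j$ and $U=u-\zeta$. With the notation \eqref{G},
\begin{equation}\label{Ueq}
U_t=z_x-\alpha U+f,\qquad f=(\LL-\alpha)\zeta-\Pi\p_x(\zeta U+\tfrac12\zeta^2).
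\end{equation}

\emph{Step 1: the $L^2$-norm.} Suppose that $|\omega(t)-\omega(s)|\le\delta\le1$ on the interval. Since $\la z_x,U\ra=0$, we have $\frac12\frac{\mathrm d}{\mathrm dt}\|U\|^2\le(C\delta-\alpha)\|U\|^2+C\delta\|U\|$. So there is $\delta_0>0$ such that $\|u(t)\|\le e^{-\alpha(t-s)/2}\|u(s)\|+C\delta$ whenever $\delta\le\delta_0$. Divide $[0,1]$ into $\max\{1,\lceil([\omega]/\delta_0)^3\rceil\}$ equal intervals and take $\delta=\min\{\delta_0,[\omega]\}$. This gives \eqref{mass}, and hence existence on $[0,1]$.

\emph{Step 2: the time step.} Fix $T\le1$, and put
\[
Y=Y(T)=1+\sup_{t\le T}\|u(t)\|_Z,\qquad\delta=Y^{-1/3}.
\]
Divide $[0,T]$ into $\lceil Y\rceil$ equal intervals, of length $h\le1/Y$. On each of them $|\omega(t)-\omega(s)|\le P\delta$, so any fixed Schwartz seminorm of $\zeta$ is at most $P\delta$. By Step 1 and \eqref{sob},
\begin{equation}\label{sizes}
\|U\|\le P,\qquad\|U_x\|+\|v\|\le PY^{1/2},\qquad\|U\|_\infty\le PY^{3/4},\qquad\|U\|_Z+\|z\|\le PY.
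\end{equation}
Moreover, $f=\tilde f_x$, where $\|\tilde f\|\le P\delta$ and $\|\tilde f\|_{H^{2,1}}\le P\delta Y$. Consequently,
\begin{equation}\label{fsizes}
\|f\|\le P\delta Y^{1/2},\qquad\|\tilde f\|_\infty\le P\delta Y^{3/4},\qquad\|f_x\|+\|Bf\|\le P\delta Y.
\end{equation}
Below, the symbol $O(\cdot)$ refers to the $L^2$-norm when it denotes a function of $X$.

\emph{Step 3: the equation for $z$.} By \eqref{Ueq},
\begin{equation}\label{zeq}
z_t=\LL z-\alpha z-\Pi(Uz_x)+\tfrac\alpha2\Pi(U^2)-\Pi(Uf)+Af .
\end{equation}
The term $Af=A(\LL-\alpha)\zeta-\Pi\LL(\zeta U+\zeta^2/2)$ need not be bounded uniformly in $N$. To isolate its singular part, write
\[
\p_y(\zeta U+\tfrac12\zeta^2)=\p_x(\zeta v)+F,\qquad F=\zeta_yU-\zeta_xv+\zeta\zeta_y .
\]
As $\LL=-\p_x^3+B\p_y$ and $B\p_x=\p_y$, this gives
\[
\Pi\LL(\zeta U+\tfrac12\zeta^2)=\Pi(\zeta\LL U)+\Pi BF+O(P\delta Y).
\]
Here $\LL U=z_x+\Pi(UU_x)=z_x+O(PY^{5/4})$. The only term of $F_y$ that is not $O(P\delta Y)$ is
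\[
-\zeta_xv_y=-\p_x(\zeta_xB^2U)+\zeta_{xx}B^2U .
\]
Hence $(I-P_0)BF=(I-P_0)\p_x^{-1}F_y=O(P\delta Y)$. Using \eqref{sizes} and \eqref{fsizes} for the remaining terms of \eqref{zeq}, we obtain
\begin{equation}\label{zeq2}
z_t=\LL z-\alpha z-\Pi((U+\zeta)z_x)-\Pi P_0BF+O(PY^{3/4}+P\delta Y^{5/4}).
\end{equation}

Define a corrector by $z^\flat_t=\LL z^\flat-\Pi P_0BF$ and $z^\flat(s)=0$. By \eqref{dual}, $\|z^\flat\|\le P\delta h^{1/2}Y^{1/2}\le P\delta$. The frequencies of $z^\flat$ satisfy $|\xi|\le1$, so also $\|z^\flat_x\|+\|z^\flat\|_{L^2_yL^\infty_x}\le P\delta$. By \eqref{trace}, it follows that $\|\p_x((U+\zeta)z^\flat)\|\le P\delta Y$. Subtract the equation for $z^\flat$ from \eqref{zeq2}, and pair the result with $2(z-z^\flat)$. The transport term contributes
\[
-2\la z,Uz_x\ra+\int\zeta_xz^2-2\la\p_x((U+\zeta)z^\flat),z\ra=-2\la z,Uz_x\ra+O(P\delta Y^2).
\]
Since $\delta Y^{9/4}=Y^{23/12}$, we arrive at
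\begin{equation}\label{dz}
\frac{\mathrm d}{\mathrm dt}\|z-z^\flat\|^2=-2\alpha\|z-z^\flat\|^2-2\la z,Uz_x\ra+O(PY^{23/12}).
\end{equation}

\emph{Step 4: the other terms of $\GG$.} Let $\mathcal R(U)=\GG(U)-\|z\|^2$. Lemma~\ref{L:cons} gives
\[
|D\mathcal R[z_x]-2\la z,Uz_x\ra|\le\e_NPY^5.
\]
The cubic part of $\mathcal R$ is $O(PY^{7/4})$, so $D\mathcal R[-\alpha U]=-2\alpha\mathcal R+O(PY^{7/4})$. In $D\mathcal R[f]$, the terms $\la U_y,f_y\ra$ and $\la U_{xx},f_{xx}\ra$ are $O(P\delta Y^2)$ after one integration by parts in $x$. The cubic part contributes
\[
2\int\tilde f(vU_y+U_xU_{xx})-2\int U(v\,Bf+U_xf_x)=O(P\delta Y^{9/4}),
\]
by \eqref{sizes} and \eqref{fsizes}. Together with \eqref{dz}, this shows that $\Phi=\|z-z^\flat\|^2+\mathcal R(U)$ satisfies
\begin{equation}\label{dPhi}
\Phi'\le-2\alpha\Phi+PY^{23/12}+\e_NPY^5.
\end{equation}

\emph{Step 5: summation.} We have $\Phi(s)=\GG(u(s))$. Replacing $U$ by $U+\zeta$ changes $z$ by $A\zeta-\Pi(\zeta U+\zeta^2/2)=O(P\delta)$, and it changes $\mathcal R$ by $O(P\delta Y)$. Thus $|\Phi(t)-\GG(u(t))|\le P\delta Y$. Over at most $2Y$ intervals, these errors add up to at most $PY^{5/3}$. Also $|\GG(u)-\|u\|_Z^2|\le PY^{7/4}$. Integrating \eqref{dPhi} over the successive intervals, we obtain
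\begin{equation}\label{final}
\|u(t)\|_Z^2\le e^{-2\alpha t}\|u_0\|_Z^2+PY^{23/12}+\e_NPY^5,\qquad t\le T.
\end{equation}
If $\e_NY(T)^5\le1$, then \eqref{final} and Young's inequality give $Y(T)\le2\|u_0\|_Z+P$. The function $Y(T)$ is continuous and $\e_N\to0$. So for large $N$ both inequalities hold up to $T=1$, which proves the first estimate in \eqref{Zest}. Substituting it into \eqref{final} at $t=1$ and using Young's inequality again, we get $\|u(1)\|_Z^2\le e^{-\alpha}\|u_0\|_Z^2+P$.
\end{proof}

\subsection{Well-posedness and the weighted estimate}\label{A:wp}

\begin{proof}[Proof of Proposition~\ref{P:path}]
We return to the notation $\zeta=\sum_j\omega_jg_j$ and $U=u-\zeta$ on $[0,1]$.

\emph{Step 1: existence.} By Lemma~\ref{L:apriori}, the solutions $u^N$ of \eqref{gal} are bounded in $L^\infty Z$, and the functions $u^N-\zeta$ are uniformly Lipschitz in $H^{-1}$. Along a subsequence, $u^N(t)\to u(t)$ for all $t$, weakly in $Z$ and strongly in $L^2_{\rm loc}$. The limit solves \eqref{path} and satisfies \eqref{mass} and \eqref{Zest}. It is continuous in $L^2$ by interpolation between $H^{-1}$ and $H^1$.

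\emph{Step 2: the bound on $u_x$.} We use the short-time Strichartz argument of~\cite{KT03,Ke04}. Let $u$ be any solution in $L^\infty Z$, and let $Y=1+\|u\|_{L^\infty Z}+[\omega]$. Then $U_t=\LL U+G$, where $G=\LL\zeta-\alpha u-\p_x(u^2/2)$. Since $H^{2,1}$ is an algebra,
\[
\|\Delta_KU\|+K^{-1}\|\Delta_KG\|\le CK^{-2}Y^2.
\]
By \eqref{stri} and Duhamel's formula, $\|\Delta_KU\|_{L^3(I;L^6)}\le CK^{-2}Y^2$ for intervals $I$ of length at most $1/K$. Summing over $K$ intervals and using Bernstein's inequality, we get
\[
\|\Delta_KU_x\|_{L^3L^\infty}\le CK^{1+1/2+1/3-2}Y^2=CK^{-1/6}Y^2.
\]
This proves \eqref{bounds}.

\emph{Step 3: uniqueness and continuity.} By Step 2, we may apply \eqref{energy} to the difference $w=u'-u$ of two solutions with the same path. Here $a=u+w/2$ and $\int w_xw^2=0$, so
\begin{equation}\label{lip0}
\|w(t)\|\le\exp\Big(\frac12\int_0^t\|u_x\|_\infty\dd s\Big)\|w(0)\|.
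\end{equation}
Uniqueness follows. If the paths differ, then $U'-U$ solves \eqref{lin} with $a=(u+u')/2$ and $f=(\LL-\alpha)(\zeta'-\zeta)-\p_x(a(\zeta'-\zeta))$. Hence $u^n\to u$ in $L^\infty L^2$ in the setting of (ii). The other two convergences follow from \eqref{sob} and \eqref{bounds}.

\emph{Step 4: the weighted estimate.} Let $\psi=\psi_L$ and $v=BU$. The weight is bounded, with $|\nabla\psi|\le1$ and $\psi\le\la X\ra$. Since $U\in L^\infty H^1$ and $U_t\in L^\infty H^{-1}$, we may pair the equation with $2\psi U$. Using $\LL U=-U_{xxx}+v_y$ and $U_y=v_x$, we find
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int\psi U^2+2\alpha\int\psi U^2&=\int\psi_x\big(2UU_{xx}-U_x^2+v^2+\tfrac23U^3\big)-2\int\psi_yUv\\
&\quad+2\int\psi U\big((\LL-\alpha)\zeta-\p_x(\zeta U+\tfrac12\zeta^2)\big).
\end{align*}
The profiles are Schwartz functions, so the right-hand side is at most $CY^3$, uniformly in $L$. Therefore
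\begin{equation}\label{weight}
\mathcal N_L(u(1))\le e^{-\alpha}\mathcal N_L(u_0)+C(1+\|u_0\|_Z+[\omega])^p,\qquad L\ge0.
\end{equation}

\emph{Step 5: the Lyapunov function.} Let $p_0\ge1$ be the exponent in the quantity $P$ of \eqref{Zest}, and put $V_*(u)=1+\|u\|_Z+\|u\|^{p_0+1}$. By \eqref{mass}, \eqref{Zest} and Young's inequality,
\[
V_*(u(1))\le e^{-\alpha/4}V_*(u_0)+C(1+[\omega])^p.
\]
For each $k\ge2$, the function $V_*^k$ satisfies an inequality of the same form. Fix an absolute $k$ larger than twice the exponents in \eqref{bounds} and \eqref{weight}, and set $V=C'V_*^k$ with $C'\ge1$. The last term in \eqref{weight} is at most $(e^{-\alpha/8}-e^{-\alpha/4})V(u_0)+C(1+[\omega])^p$. This gives \eqref{lyap} with $\kappa=e^{-\alpha/8}$. If $C'$ and then the constants in $\Xi$ are chosen large enough, \eqref{lip} follows from \eqref{lip0} and \eqref{bounds}.
\end{proof}

\subsection{Exponential recurrence}

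Recall the constants \eqref{const} and the set \eqref{Dd}.

\begin{lemma}\label{L:rec}
Let $d>0$, and let two solutions be driven by the same noise. The first integer time $\vartheta\ge0$ at which $(u_n,u'_n)\in\mathcal D_d$ satisfies
\[
\PP(\vartheta>n)\le C\big(V(u_0)+V(u_0'))e^{-cn},
\]
where $C,c>0$ do not depend on the initial data.
\end{lemma}

\begin{proof}
Write $\mathbf V_n=V(u_n)+V(u'_n)$. Since $\Xi(0)\le M$, we have $\Xi(\omega)\le2M$ for $[\omega]\le\delta$ if $\delta$ is small. By \eqref{lyap}, a step with such a path preserves the inequality $\mathbf V\le R_0$. By \eqref{mass}, we can decrease $\delta$ and choose $n_0$ with $\kappa^{n_0}\le1/4$ so that $n_0$ such steps lead from $\{\mathbf V\le R_0\}$ into $\mathcal D_d$. Let $q=\gamma([\omega]\le\delta)^{n_0}>0$ and $b=R_0/q$. As $\EE\mathbf V_{n_0}\le\mathbf V_0/4+R_0/2$,
\[
\EE\big[(\mathbf V_{n_0}+b)\mathbf 1_{\vartheta>n_0}\big]\le\tfrac14\mathbf V_0+\tfrac12R_0+b-R_0\mathbf 1_{\mathbf V_0\le R_0}\le(1-q/8)(\mathbf V_0+b).
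\]
Iterating by the Markov property, we get $b\,\PP(\vartheta>kn_0)\le(1-q/8)^k(\mathbf V_0+b)$.
\end{proof}

\subsection{A saturating pair of profiles}

\begin{proposition}\label{P:sat}
Under the conditions stated after \eqref{pair}, the pair $g_1,g_2$ satisfies \eqref{band} and is saturating.
\end{proposition}

\begin{proof}
Condition \eqref{band} is clear. Write $\chi=\chi_1(x)\chi_2(y)$ and $\phi=kx+ly$. The functions $\chi,g_1,g_2$ are real-analytic.

\emph{Step 1: an algebra of multipliers.} Put $T_af=\p_x(af)$ and $[a,b]=ab_x-a_xb$, so that $T_aT_b-T_bT_a=T_{[a,b]}$. Let $\mathfrak g$ be the Lie algebra generated by $g_1,g_2$. Then $T_a\mathscr H\subset\mathscr H$ for all $a\in\mathfrak g$. Note that $\chi^2=k^{-1}[g_1,g_2]\in\mathfrak g$.

Let $\mathscr R$ be the algebra of real-analytic functions $r\in\mathcal S$ with $r\mathfrak g\subset\mathfrak g$. The formula $[a,re]-r[a,e]=ar_xe$ shows that
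\begin{equation}\label{der}
ar_x\in\mathscr R\qquad\text{for }a\in\mathfrak g,\ r\in\mathscr R.
\end{equation}
Let $\sum$ denote the sum over cyclic permutations of $a,b,c$, and let $\mathcal W=\sum a_{xx}[b,c]$ be their Wronskian. Razmyslov's identity states that
\[
\sum[a,[[b,c],e]]=-2\mathcal We .
\]
To verify it, expand $[a,[h,e]]=ahe_{xx}-a_xhe_x+(a_xh_x-ah_{xx})e$ with $h=[b,c]$. We have $\sum ah=\sum a_xh=0$, and differentiating these relations gives $\sum a_xh_x=-\mathcal W$ and $\sum ah_{xx}=\mathcal W$. Thus $\mathcal W\in\mathscr R$ whenever $a,b,c\in\mathfrak g$. For the triple $(g_1,g_2,\chi^2)$ we obtain
\[
r_0=k\chi^3(\chi_{xx}+k^2\chi)\in\mathscr R .
\]

\emph{Step 2: separation of points.} By analyticity, the set $\Sigma$ of all $y$ such that $\chi_2(y)=0$, or $\chi_2^2(y+n\pi/l)=\chi_2^2(y)$ for some integer $n\ne0$, is countable. Fix $X_0=(x_0,y_0)$ with $y_0\notin\Sigma$. The analytic function $r_0(\cdot,y_0)$ is not constant, so $(\chi^2\p_x)^nr_0(X_0)\ne0$ for some $n\ge1$. By \eqref{der}, there is therefore $r\in\mathscr R$ such that $\chi^2r_x\in\mathscr R$ does not vanish at $X_0$.

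Let $\mathscr F$ be the algebra of quotients $r_1/r_2$ with $r_i\in\mathscr R$ and $r_2(X_0)\ne0$, taken inside the field of quotients of real-analytic functions on $\R^2$. It is invariant under $\chi^2\p_x$. It contains $g_jr_x/(\chi^2r_x)=g_j/\chi^2$ for $j=1,2$, the sum $\chi^{-2}$ of their squares, and the inverse $\chi^2$ of this sum. Hence $\mathscr F$ is invariant under $\p_x$ and contains
\begin{equation}\label{list}
\cos2\phi,\qquad\sin2\phi,\qquad\p_x^n(\chi^2)\ \ (n\ge0),\qquad\p_x^n\log\chi_1\ \ (n\ge1).
\end{equation}

Suppose that every element of $\mathscr R$ has the same value at $X_1=(x_1,y_1)$ as at $X_0$. The same is then true of the functions \eqref{list}. By analyticity, $\chi^2(x_0+s,y_0)=\chi^2(x_1+s,y_1)$ for all $s$. Integration in $s$ gives $\chi_2^2(y_0)=\chi_2^2(y_1)$, and then $x_1=x_0$ because $\chi_1$ is not periodic. Comparing the values of $e^{2i\phi}$, we get $y_1-y_0\in(\pi/l)\mathbb Z$. As $y_0\notin\Sigma$, we conclude that $X_1=X_0$.

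The differentials of the functions \eqref{list} at $X_0$ span $\R^2$. Indeed, the first two give the direction $(k,l)$, and the last ones give $(1,0)$, since $\log\chi_1$ is analytic and not affine. So the differentials of the elements of $\mathscr R$ at $X_0$ also span $\R^2$.

\emph{Step 3: density.} Two elements of $\mathscr R$ form a chart near $X_0$. Moreover, $\mathscr R$ separates $X_0$ from every other point of the compact space $\R^2\cup\{\infty\}$. Hence there is a map $\Psi:\R^2\to\R^n$, with components in $\mathscr R$, that embeds a neighborhood $O$ of $X_0$ and satisfies $\Psi(X_0)\notin\overline{\Psi(\R^2\setminus O)}$. Each $\varphi\in C_c^\infty$ supported sufficiently near $X_0$ is then a smooth function of $\Psi$. By the Weierstrass theorem, there are polynomials $q_i$ such that $q_i(\Psi)\to\varphi$ uniformly on $\R^2$, together with first derivatives. Since $q_i(\Psi)g_j\in\mathfrak g$,
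\[
\p_x\big(q_i(\Psi)\chi^2\big)=T_{q_i(\Psi)g_1}g_1+T_{q_i(\Psi)g_2}g_2\in\mathscr H .
\]
Thus $\p_x(\varphi\chi^2)$ belongs to the closure of $\mathscr H$ in $L^2$.

Let $\rho\in L^2$ be orthogonal to $\mathscr H$. We have shown that the distribution $\rho_x$ vanishes on an open set containing $\R\times(\R\setminus\Sigma)$. For each $n$, this open set contains $(-n,n)\times I_n$, where $I_n\subset\R$ is open and of full measure. So $\rho(\cdot,y)$ is constant for almost every $y$, and therefore $\rho=0$.
\end{proof}

\end{document}
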